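\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\sHilb}{sHilb}
\DeclareMathOperator{\ad}{ad}

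\title{Non-unitary braidings on unitary tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify finitely generated unitary tensor categories equipped with a braiding, relative to those whose braiding is unitary. Earlier results of this kind assumed fusion rules of Lie type, or a braiding with very few eigenvalues. Without such assumptions we show that, after removing a compact group, every example is a full braided subcategory of a product of Drinfeld--Jimbo categories at positive real $q$, a lattice, and a category with a unitary braiding. In particular, the Doplicher--Roberts theorem extends to self-adjoint braidings on these categories, with compact quantum groups in place of compact groups.
\end{abstract}

\maketitle

\section*{Introduction}

A unitary tensor category is a rigid C$^*$-tensor category with simple unit. Each of its simple objects gives a subfactor planar algebra. A braiding is a natural family of isomorphisms $c_{X,Y}\colon X\ot Y\to Y\ot X$ satisfying the hexagon identities. In this article we assume no compatibility between $c$ and the $*$-structure.

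There are two familiar sources of braidings which are not unitary. The first is elementary. Given a lattice $L$ and a bicharacter $\beta\colon L\times L\to\mathbb R_{>0}$, let $\Hilb(L,\beta)$ be the category of finite dimensional $L$-graded Hilbert spaces, braided by $\beta$ times the flip. The second is $\Rep U_q(\fg)$, for a simple Lie algebra $\fg$ and a real number $q>0$ with $q\ne1$.

Doplicher and Roberts proved that a unitary tensor category with a unitary symmetry is the representation category of a compact group, possibly with the symmetry modified by signs \cite{DR}. Extending their theorem to braidings, so that quantum groups emerge from the axioms as compact groups do, is a long-standing problem; see the survey \cite{Pin2}. Pinzari characterized $\Rep SU_q(d)$ using a Hecke symmetry and a quantum determinant \cite{Pin1}. Kazhdan and Wenzl recognized type $A$ from its fusion rules \cite{KW}, and Tuba and Wenzl did the same for braided categories of types $B$, $C$ and $D$ \cite{TW}. For planar algebras generated by one 2-box satisfying a quadratic relation, a braiding leads to the BMW algebras \cite{Wen,BJL,Liu}. Galindo showed that every braiding on a unitary fusion category is unitary \cite{Gal}. To our knowledge, the question of which non-unitary braidings exist in general has remained open.

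We answer it for all finitely generated categories. Given a braided category $\cC$, let $\cT$ be the full subcategory of objects $g$ with trivial twist such that $c_{X,g}$ is unitary, with inverse $c_{g,X}$, for all $X$. By \cite{DR}, $\cT\cong\Rep G$ for a compact group $G$. We prove

\begin{mainthm}\label{thm:Main}
Let $\cC$ be a finitely generated unitary tensor category with a braiding $c$. Then there is a unitary braided tensor functor
$$
\Phi\colon\cC\longrightarrow \Rep U_{q_1}(\fg_1)\boxtimes\cdots\boxtimes\Rep U_{q_r}(\fg_r)\boxtimes\Hilb(L',\beta')\boxtimes\cD,
$$
where $r\ge0$, the $\fg_i$ are simple Lie algebras, the $q_i\neq1$ are positive, $\beta'$ is a positive bicharacter on a lattice $L'$, and $\cD$ is a unitary tensor category with a \emph{unitary} braiding.

Moreover, $\Phi$ sends the objects of $\cT$ to multiples of the unit, and sends no simple object outside $\cT$ to an object containing the unit. In particular, $\Phi$ is fully faithful if $\cT$ is trivial.
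\end{mainthm}

The second paragraph says that $\Phi$ is de-equivariantization by $G$, followed by a full embedding. Thus the two familiar sources account for all failure of unitarity. We place no further restriction on $\cD$, and every unitary braided fusion category occurs there.

Call $c$ \emph{self-adjoint} if $c_{X,Y}^*=c_{Y,X}$ for all $X,Y$. A unitary symmetry is exactly a braiding which is both unitary and self-adjoint.

\begin{maincor}\label{cor:Main}
Let $\cC$ be as in Theorem \ref{thm:Main}.
\begin{enumerate}
\item If $c$ is self-adjoint, then $\cD$ can be taken to be the category $\sHilb$ of super Hilbert spaces, and $\cC$ is the representation category of a compact quantum group.
\item $\cC$ is amenable if and only if the unitary part $c|c|^{-1}$ of $c$ is a braiding.
\item If $\cC$ has no nontrivial proper tensor subcategory and $c$ is not unitary, then $\cC$ is the category of representations of some $U_q(\fg)$ with weights in the root lattice.
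\item If $\cT$ is trivial, then the planar algebra of any simple object is a tensor product of planar algebras of irreducible $U_{q_i}(\fg_i)$-modules with the planar algebra of an object in a category with a unitary braiding.
\end{enumerate}
\end{maincor}

Part (2) gives a converse to the theorem of Longo and Roberts that a unitary braiding forces amenability \cite[Theorem 5.31]{LR}.

One step of our method parallels the work of Liu, Morrison and Penneys \cite[Section 3]{LMP}. They find an element of a graph planar algebra which satisfies braid relations up to scalars and lower order terms. These relations force closed diagrams to be scalars, and positivity is inherited from the graph, so the element generates a subfactor planar algebra. We argue similarly on a graph obtained by moving off to infinity in the fusion graph of $\cC$. There the braiding is triangular, and its leading term satisfies the braid relations. We have no quadratic relation, but the braid relations alone show that closed diagrams are scalars. This produces a new category, in which a simple object has split. After finitely many such steps, the leading term is unitary up to scalars. The lower order terms then give the generators of a quantum group.

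Several other ingredients have precedents. For a known quantum group, the maximal torus appears at infinity in the theory of Poisson boundaries \cite{Izu,NY1}, and triangularity at infinity is familiar from the dynamical Yang--Baxter equation \cite{ABRR}. Recovering a Cartan matrix from skew-primitive elements follows Rosso \cite{Ros} and Andruskiewitsch--Schneider \cite{AS}. Proposition \ref{prop:Unique} is modelled on the uniqueness of the quasi-$R$-matrix \cite[Theorem 4.1.2]{Lus}, and Lemma \ref{lem:Channels} extends a computation for braidings on representations of groups \cite{Dav}.

\subsection*{Outline}

Section \ref{sec:Background} collects background and some properties of $c^*c$. In Section \ref{sec:Proof} we prove Theorem \ref{thm:Main} and Corollary \ref{cor:Main}, using the two sections which follow. Section \ref{sec:Graph} constructs the leading term of a braiding, and Section \ref{sec:Roots} identifies the lower order terms. One computation is postponed to Appendix \ref{sec:Appendix}.

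\section{Braidings and their absolute values}\label{sec:Background}

\subsection{Notation for tensor categories}

We refer to \cite{LR,NT} for unitary tensor categories. We take them to be strict, with direct sums and subobjects, and we suppress the tensor structure of functors. Tensor subcategories are full and closed under duals and subobjects. We write $\ol X$ for the dual of $X$ and $d(X)$ for its dimension. Unitary tensor functors are faithful and do not increase dimensions \cite{LR}. A lattice is a finitely generated free abelian group.

A category is \emph{finitely generated} if it has a self-dual object $X_0$ such that every simple object is a summand of a tensor power of $X_0$. We fix such an $X_0\in\cC$. A category is \emph{amenable} if the fusion matrix of every object $X$ has norm $d(X)$. This norm is bounded by the value at $X$ of any dimension function \cite[Section 2.7]{NT}.

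\subsection{Results on transparent objects}\label{sec:Transparent}

An object $g$ is \emph{transparent} for a braiding $u$ if $u_{g,X}u_{X,g}=1$ for all $X$. If $u$ is unitary, a transparent simple object has twist $1$ or $-1$, and is called a boson or a fermion accordingly. High exterior powers of a boson vanish, as do high symmetric powers of a fermion \cite{DR}. Hence braided functors respect this distinction.

\begin{thm}[M\"uger \cite{Mug}]\label{thm:Muger}
Let $\cP$ be a unitary tensor category with a unitary braiding. There is a unitary tensor category $\cD$ with a unitary braiding $u$, and a unitary braided functor $\cP\to\cD$ sending all transparent bosons to multiples of $\one$. Every object of $\cD$ is a summand of an object in the image.
\end{thm}

The product of two fermions is a sum of bosons. So the transparent fermions of $\cP$, if there are any, are sent to multiples of a single transparent object $f$, with $f\ot f\cong\one$ and $u_{f,f}=-1$. For $W\in\cD$ we set
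$$
\End^s(W)=\End(W)\oplus\Hom(W,W\ot f),
$$
and call the two summands even and odd. If there is no $f$, we set $\End^s(W)=\End(W)$.

This is a finite dimensional C$^*$-algebra, namely the endomorphism algebra of the free module $W\ot(\one\oplus f)$ over the group algebra $\one\oplus f$. The algebra $\End^s(W')$ embeds in $\End^s(W\ot W')$ by $y\mapsto1\ot y$. So does $\End^s(W)$, by moving $f$ past $W'$ using $u$. Since $f$ is transparent and $u_{f,f}=-1$, odd elements of the two factors anticommute, and all other homogeneous pairs commute. The trace of a product of elements of the two factors is the product of their traces. Thus the graded tensor product $\End^s(W)\ot\End^s(W')$ is a $*$-subalgebra of $\End^s(W\ot W')$.

\subsection{Results on quantum groups}\label{sec:Quantum}

Let $(a_{ij})$ be a Cartan matrix of finite type, and let $v_i\ne1$ be positive numbers with $v_i^{a_{ij}}=v_j^{a_{ji}}$. Let $U$ be the Hopf $*$-algebra generated by $E_i$, $F_i=E_i^*$, and commuting self-adjoint group-like elements $k_i^{\pm1}$, with
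$$
k_iE_jk_i^{-1}=v_i^{a_{ij}/2}E_j,\qquad
[E_i,F_j]=\delta_{ij}\frac{k_i^2-k_i^{-2}}{v_i-v_i^{-1}},\qquad
\Delta E_i=E_i\ot k_i+k_i^{-1}\ot E_i,
$$
and the Serre relations $\ad(E_i)^{1-a_{ij}}(E_jk_j^{-1})=0$ for $i\ne j$. Here $\ad(x)y=\sum x_{(1)}yS(x_{(2)})$. The algebra $U$ is a tensor product of algebras $U_q(\fg)$, one for each component of the Dynkin diagram. We write $\Rep U$ for its finite dimensional $*$-representations in which the $k_i$ are positive.

\begin{fact}[\cite{KS,NT}]\label{fact:R}
The category $\Rep U$ has the classical fusion rules, and $k_i^2$ acts on vectors of weight $\mu$ by $v_i^{\langle\mu,\alpha_i^\vee\rangle}$. It is braided by the flip composed with $\beta_0\Theta^0$. Here $\beta_0$ is the positive symmetric bicharacter on the weight lattice with $\beta_0(\alpha_i,\mu)=v_i^{-\langle\mu,\alpha_i^\vee\rangle}$, and
$$
\Theta^0=1+\sum_\alpha\Theta^0_\alpha,
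$$
where $\alpha$ runs over the nonzero sums of simple roots and $\Theta^0_\alpha\in U\ot U$ has weight $(-\alpha,\alpha)$.
\end{fact}

Replacing $q$ by $q^{-1}$ reverses the braiding, so both mirror images are included.

\subsection{Results on $c^*c$}

For a braiding $c$ on a unitary tensor category, we put
$$
Q_{X,Y}=c_{X,Y}^*c_{X,Y}\in\End(X\ot Y).
$$
This is positive, invertible and natural in both variables. The hexagon identities give
\begin{align}
Q_{X\ot Y,Z}&=(1\ot c_{Y,Z})^*(Q_{X,Z}\ot1)(1\ot c_{Y,Z}),\label{eq:Left}\\
Q_{X,Y\ot Z}&=(c_{X,Y}\ot1)^*(1\ot Q_{X,Z})(c_{X,Y}\ot1).\label{eq:Right}
\end{align}
The half twist on three strands is $h=c_{Y\ot X,Z}(c_{X,Y}\ot1)=c_{X,Z\ot Y}(1\ot c_{Y,Z})$. Computing $h^*h$ from each expression gives
\begin{equation}\label{eq:Cocycle}
(Q_{X,Y}\ot1)\,Q_{X\ot Y,Z}=(1\ot Q_{Y,Z})\,Q_{X,Y\ot Z}.
\end{equation}
On each side the two factors commute, by naturality.

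\begin{lem}\label{lem:Bounded}
Let $Y$ be simple, and suppose $\|\log Q_{\ol Y\ot Y,\Lambda}\|$ is bounded as $\Lambda$ runs over the simple objects. Then $Q_{Y,\Lambda}$ is a scalar for every simple $\Lambda$.
\end{lem}

\begin{proof}
By naturality, the bound holds for all objects $\Lambda$. Fix a simple summand $g$ of $\ol Y\ot Y$ and a simple $\Lambda$. The normalized partial trace of $Q_{g,\Lambda}^{\pm1}$ over $\Lambda$ is a positive scalar $t_\pm$. By \eqref{eq:Right} and its inverse, the corresponding scalar for $\Lambda^{\ot n}$ is $t_\pm^n$. Hence $t_\pm\le1$. The positive operator $Q_{g,\Lambda}+Q_{g,\Lambda}^{-1}-2$ therefore has trace at most zero, so $Q_{g,\Lambda}=1$.

Thus $Q_{\ol Y\ot Y,\Lambda}=1$, and \eqref{eq:Left} becomes
$$
Q_{\ol Y,\Lambda}\ot1_Y=1_{\ol Y}\ot(c_{Y,\Lambda}c_{Y,\Lambda}^*)^{-1}.
$$
Taking the partial trace over $\ol Y$ shows that $c_{Y,\Lambda}$ is a scalar multiple of a unitary.
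\end{proof}

\begin{defn}
An object $g$ is \emph{Hermitian} if $c_{X,g}=c_{g,X}^*$ for all $X$.
\end{defn}

Both sides of this equation define braidings, so the Hermitian objects form a tensor subcategory. The following lemma is proved in Appendix \ref{sec:Appendix}.

\begin{lem}\label{lem:Channels}
$Q_{X,Y}$ is a finite sum of morphisms $(a\ot1_Y)(1_X\ot b)$, where $a\colon X\ot g\to X$, $b\colon Y\to g\ot Y$, and $g$ is simple and Hermitian.
\end{lem}

\section{Proof of the main result}\label{sec:Proof}

Let $\Pi$ be a unitary tensor functor and $\Gamma$ an abelian group. A \emph{$\Gamma$-grading} of $\Pi$ is a family of finite orthogonal decompositions $\Pi X=\bigoplus_{\mu\in\Gamma}X_\mu$, natural in $X$, with $(X\ot Y)_\gamma=\bigoplus_{\mu+\nu=\gamma}X_\mu\ot Y_\nu$.

\begin{defn}
A \emph{degeneration} of $(\cC,c)$ consists of a unitary tensor category $\cP$ with a braiding $c^0$, and a unitary tensor functor $\Pi\colon\cC\to\cP$ graded by a totally ordered abelian group, such that
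\begin{itemize}
\item every object of $\cP$ is a summand of some $\Pi X$, and
\item $\Pi(c_{X,Y})-c^0_{\Pi X,\Pi Y}$ maps $X_\mu\ot Y_\nu$ into $\bigoplus_{\alpha>0}Y_{\nu+\alpha}\ot X_{\mu-\alpha}$.
\end{itemize}
\end{defn}

Degenerations compose. Indeed, if $\Pi'$ is a degeneration of $(\cP,c^0)$ with braiding $c^{00}$, we grade $\Pi'\Pi$ by the product of the two groups, ordered lexicographically. In
$$
\Pi'\Pi(c)-c^{00}=\Pi'\big(\Pi(c)-c^0\big)+\big(\Pi'(c^0)-c^{00}\big),
$$
the first term lowers the first coordinate of the degree of $X$. The second term preserves that coordinate and lowers the other.

\begin{thm}\label{thm:Helper}
Let $(\cC,c)$ be as in Theorem \ref{thm:Main}. There is a category $(\cD,u)$ as in Section \ref{sec:Transparent}, a unitary tensor functor $\Pi\colon\cC\to\cD$ graded by a totally ordered lattice $L$, and a positive bicharacter $\beta$ on $L$, with the following properties.
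\begin{enumerate}
\item $\Pi X_0$ generates $\cD$, and the degrees occurring in $\Pi X_0$ generate $L$.
\item $\Pi(c)=u\beta\Theta$, where $\beta$ acts on $X_\mu\ot Y_\nu$ by $\beta(\mu,\nu)$, and $\Theta=1+\sum_{\alpha>0}\Theta_\alpha$ with $\Theta_\alpha$ mapping $X_\mu\ot Y_\nu$ to $X_{\mu-\alpha}\ot Y_{\nu+\alpha}$.
\item $\Pi$ sends Hermitian objects to sums of copies of $\one$ and $f$. It sends objects of $\cT$ to multiples of $\one$ in degree $0$.
\item $\Theta_{X,Y}\in\End^s(\Pi X)\ot\End^s(\Pi Y)$.
\end{enumerate}
\end{thm}

\begin{proof}
Begin with the identity functor, trivially graded. Suppose we have a degeneration $\Pi\colon\cC\to\cP$, and some simple summand $Y$ of $\Pi X_0$ fails the hypothesis of Lemma \ref{lem:Bounded} in $(\cP,c^0)$. By Theorem \ref{thm:Split} below, there is a further degeneration in which $Y$ is no longer simple. The number of simple summands of $\Pi X_0$ is at most $d(X_0)$, so this can happen only finitely often.

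We thus reach a degeneration, graded by some $\Gamma$, in which $|c^0_{Y,Z}|$ is a scalar for all simple $Y\subset\Pi X_0$ and all simple $Z\in\cP$. By \eqref{eq:Left}, it is a scalar $\beta(Y,Z)$ for all simple $Y,Z\in\cP$. By \eqref{eq:Left} and \eqref{eq:Right}, assigning to $Y$ the pair of functions $(\beta(Y,\cdot),\beta(\cdot,Y))$ is a grading of $\cP$. The grading group $\Gamma'$ is finitely generated and torsion free, and $\beta$ is a bicharacter on it. Hence $u=c^0\beta^{-1}$ is a unitary braiding on $\cP$.

Choose a total order on $\Gamma'$, and refine the grading of $\Pi$ to the lexicographic product $\Gamma\times\Gamma'$. Let $L$ be the subgroup generated by the degrees in $\Pi X_0$. Finally, compose $\Pi$ with the functor $(\cP,u)\to\cD$ of Theorem \ref{thm:Muger}. This gives (1) and (2).

If $g$ is Hermitian, the leading terms of $c_{X,g}=c_{g,X}^*$ give $\beta(\mu,\nu)u_{X_\mu,g_\nu}=\beta(\nu,\mu)u_{g_\nu,X_\mu}^*$ in $\cP$. As $u$ is unitary, the two scalars agree, and the image of $g$ in $\cP$ is transparent for $u$. If $g\in\cT$, then by Theorem \ref{thm:Split} its image has degree $0$ and lies in the subcategory $\cT$ of the target at every stage. Its image in $\cP$ therefore has trivial degree in $\Gamma'$, and is a sum of transparent bosons for $u$. This proves (3).

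Let $B$ be the even part of $\End^s(\Pi X)\ot\End^s(\Pi Y)$. It is a C$^*$-subalgebra of $\End(\Pi X\ot\Pi Y)$, and it contains the projections onto the $X_\mu\ot Y_\nu$. By (3) and Lemma \ref{lem:Channels}, it contains $\Pi(Q_{X,Y})$. Now $R=\beta\Theta$ satisfies $R^*R=\Pi(Q_{X,Y})$. It is block triangular for the decomposition $\bigoplus_\mu X_\mu\ot\Pi Y$, and its diagonal blocks are positive. So $R$ is the block Cholesky factor of $\Pi(Q_{X,Y})$. That factor is unique, and Gaussian elimination computes it inside $B$. This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Take $\Pi$ as in Theorem \ref{thm:Helper}. In Section \ref{sec:Roots} we show that an algebra $U$ as in Section \ref{sec:Quantum} acts naturally on the objects $\Pi X$, compatibly with its coproduct and its $*$-structure. The generator $E_i$ has some degree $\alpha_i\in L$. Propositions \ref{prop:Cartan} and \ref{prop:Unique} give $\beta\Theta=\beta'\beta_0\Theta^0$, where $\beta'$ is a positive bicharacter on the lattice
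$$
L'=L\big/\big(L\cap\textstyle\sum_i\mathbb Q\alpha_i\big).
$$
The action of $U$ preserves the induced $L'$-grading. An $L'$-graded object of $\cD$ with such an action is the same as an object of $\Rep U\boxtimes\Hilb(L',\beta')\boxtimes\cD$. This defines $\Phi$, and the formula $\Pi(c)=u\beta'\beta_0\Theta^0$ says that $\Phi$ is braided.

By Theorem \ref{thm:Helper}(3), $\Phi$ sends $\cT$ to multiples of the unit. Conversely, let $g$ be simple and let $\xi\colon\one\to\Phi(g)$ be nonzero. Let $x$ be either $Q_{X,g}-1$ or $c_{g,X}c_{X,g}-1$. By naturality in the target, $\Phi(x)(1\ot\xi)=0$. The partial trace of $x^*x$ over $X$, taken in $\cC$, is a scalar whose image under $\Phi$ kills $\xi$. So it vanishes, and $x=0$. Finally $g$ is not a fermion, since no symmetric power of $\Phi(g)$ vanishes. Hence $g\in\cT$.

If $\cT$ is trivial, $\Phi$ is therefore bijective on the spaces $\Hom(\one,X)$, and it is fully faithful by Frobenius reciprocity.
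\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Main}]
(1) Every object is Hermitian, so $\cD$ is generated by $\one$ and $f$, and $\cD\subset\sHilb$. Forgetting the parity turns $\Pi$ into a unitary fiber functor. Now apply Woronowicz's Tannaka--Krein theorem \cite{Wor}.

(2) A category with a unitary braiding is amenable \cite[Theorem 5.31]{LR}, \cite[Theorem 3.5]{NY2}. Conversely, suppose $\cC$ is amenable. Since $X\mapsto d(\Pi X)$ is a dimension function, we have $d(X)\le d(\Pi X)\le d(\Phi X)\le d(X)$. The quantum dimension of a nontrivial irreducible $U$-module exceeds its ordinary dimension, so $U$ acts trivially. Thus $\Theta=1$ and $\Pi(c|c|^{-1})=u$. As $\Pi$ is faithful, $c|c|^{-1}$ satisfies the hexagon identities.

(3) The category $\cC$ has no faithful grading by a nonzero lattice, since the degrees divisible by $2$ would give a nontrivial proper subcategory. If $\one$ were the only Hermitian simple object, Lemma \ref{lem:Channels} would make $Q$ a scalar on each pair of simple objects. As $Q\neq1$, this would give such a grading, as in the proof of Theorem \ref{thm:Helper}. Hence every object is Hermitian. Also $\cT\ne\cC$, so $\cT$ is trivial.

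By (1), $\cC$ is a tensor subcategory of $\Rep U\boxtimes\Hilb(L',\beta')\boxtimes\sHilb$. Its $L'$-grading is trivial. So is its parity grading, since otherwise $\cC$ has just two simple objects, both invertible, and $c$ is unitary. Thus $\cC\subset\Rep U$. The fusion rules of $\Rep U$ are those of a compact simply connected group, and a minimal nontrivial tensor subcategory corresponds to the adjoint group of one simple factor.

(4) Here $\Phi$ is fully faithful, and a simple object of the target is a product of simple objects of the factors.
\end{proof}

\section{The leading term of a braiding}\label{sec:Graph}

In this section $(\cC,c)$ is any finitely generated unitary tensor category with a braiding.

\begin{thm}\label{thm:Split}
Let $Y_0$ and $\Lambda_1,\Lambda_2,\dots$ be simple objects with $\|\log Q_{\ol{Y_0}\ot Y_0,\Lambda_n}\|\to\infty$. Then there is a degeneration $\Pi\colon\cC\to\cP$ such that $\Pi Y_0$ is not simple. Moreover, if $g\in\cT$, then $\Pi g$ has degree $0$ and lies in the subcategory $\cT$ of $(\cP,c^0)$.
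\end{thm}

\subsection{A graph planar algebra at infinity}

Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $\cM$ be the following C$^*$-category. An object is a sequence $m=(m_n)$ such that, for some fixed $X\in\cC$, every $m_n$ is a summand of $X\ot\Lambda_n$. Morphisms are bounded sequences of morphisms, modulo those whose norms tend to $0$ along $\omega$. Since
$$
\dim\Hom(X\ot\Lambda_n,Y\ot\Lambda_n)\le d(X)d(Y),
$$
the category $\cM$ is semisimple. The object $\Lambda=(\Lambda_n)$ is simple, $\cC$ acts on the left, and every object is a summand of some $X\ot\Lambda$.

Let $\cG$ be the C$^*$-tensor category with the same objects as $\cC$, in which a morphism $X\to Y$ is a bounded natural transformation between the functors $X\ot-$ and $Y\ot-$ on $\cM$. Its tensor product is given by
$$
(\eta\ot1_Y)_m=\eta_{Y\ot m},\qquad(1_Y\ot\eta)_m=1_Y\ot\eta_m.
$$
This is the graph planar algebra \cite{Jon} of the fusion graph of $\cM$, written as a category. There is an evident unitary tensor functor $\Pi\colon\cC\to\cG$. As usual, a closed diagram in $\cG$ need not be a scalar. It is a bounded function on the vertices of the graph, that is, on the simple objects of $\cM$.

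Let $\Gamma$ be the group of real sequences, modulo those which are bounded on some set in $\omega$. It is totally ordered, a class being positive if it tends to $+\infty$ along $\omega$. Given $X\in\cC$ and $m\in\cM$, the operators $\log Q_{X,m_n}$ have boundedly many eigenvalues. So for $\omega$-almost all $n$ we may list them as $t_1(n)<\dots<t_l(n)$, with $l$ fixed. For $\mu\in\Gamma$, let $(e_X^\mu)_m$ be the sum of the spectral projections for those $t_j$ whose class is $\mu$. Since $Q$ is natural, $e_X^\mu$ is a projection in $\End_\cG(X)$, and it is natural in $X$.

\begin{lem}\label{lem:Triangular}
\mbox{}
\begin{enumerate}
\item $e^\gamma_{X\ot Y}=\sum_{\mu+\nu=\gamma}e_X^\mu\ot e_Y^\nu$.
\item If $\mu'>\mu$, then
$$
(1\ot e_X^{\mu'})\,\Pi(c_{X,Y})\,(e_X^\mu\ot1)=0
\quad\text{and}\quad
(e_X^{\mu'}\ot1)\,\Pi(c_{X,Y})^{-1}\,(1\ot e_X^\mu)=0.
$$
\item For each $X$, only finitely many $e_X^\mu$ are nonzero.
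\end{enumerate}
\end{lem}

\begin{proof}
We check (1) and (2) at an object $m$, where all sums are finite. By \eqref{eq:Cocycle},
$$
\log Q_{X,Y}\ot1+\log Q_{X\ot Y,m_n}=1\ot\log Q_{Y,m_n}+\log Q_{X,Y\ot m_n}.
$$
The two terms on each side commute, and the first term on the left is bounded independently of $n$. Grouping the eigenvalues by their classes in $\Gamma$ gives (1).

By \eqref{eq:Right}, there are unitaries $w_n$ with
$$
c_{X,Y}\ot1_{m_n}=(1\ot Q_{X,m_n})^{-1/2}\,w_n\,Q_{X,Y\ot m_n}^{1/2}.
$$
So the block of $c_{X,Y}\ot1$ from the eigenspace of $\log Q_{X,Y\ot m_n}$ for $t$ to the eigenspace of $1\ot\log Q_{X,m_n}$ for $t'$ has norm at most $e^{(t-t')/2}$. This tends to $0$ when the class of $t'$ exceeds that of $t$. Inverting the displayed formula gives the same estimate for $c_{X,Y}^{-1}$, and (2) follows.

By (2), the diagonal blocks $(1\ot e_X^\mu)\Pi(c_{X,Y})(e_X^\mu\ot1)$ are invertible. Hence if $(e_X^\mu)_\Lambda=0$, then $(e_X^\mu)_{Y\ot\Lambda}=0$ for all $Y$, and so $e_X^\mu=0$. This gives (3).
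\end{proof}

\subsection{Evaluating closed diagrams}

Let $\cP_0\subset\cG$ be the linear tensor $*$-subcategory (not full) generated by the morphisms of $\cC$ and the projections $e_X^\mu$. It contains
$$
c^0_{X,Y}=\sum_\mu(1\ot e_X^\mu)\,\Pi(c_{X,Y})\,(e_X^\mu\ot1).
$$

\begin{prop}\label{prop:Evaluable}
The morphisms $c^0_{X,Y}$ form a braiding on $\cP_0$, and every closed diagram in $\cP_0$ is a scalar.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Triangular}(2), the diagonal part of $\Pi(c_{X,Y})^{-1}$ is inverse to $c^0_{X,Y}$. The morphism $\Pi(c_{X,Y})$ preserves the total degree. So $c^0_{X,Y}$ preserves the degrees of both $X$ and $Y$, while every other block lowers the degree of $X$ and raises that of $Y$.

In $c_{X,Y\ot Z}=(1\ot c_{X,Z})(c_{X,Y}\ot1)$, neither factor can raise the degree of $X$. Hence the diagonal part of the product is the product of the diagonal parts. The same holds for $c_{X\ot Y,Z}=(c_{X,Z}\ot1)(1\ot c_{Y,Z})$, where neither factor can lower the degree of $Z$. Thus $c^0$ satisfies the hexagon identities. It is natural for the projections $e_X^\mu$, and also for the morphisms of $\cC$, which preserve degrees. By the hexagon identities, it is natural for all of $\cP_0$.

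Now let $z\in\End_{\cP_0}(\one)$. Using $c^0$, we can pull $z$ across a strand, so $z\ot1_X=1_X\ot z$. Evaluated at $\Lambda$, this reads $z_{X\ot\Lambda}=1_X\ot z_\Lambda$. Every vertex of the graph is a summand of some $X\ot\Lambda$, so $z$ is the constant function with value $z_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Split}]
The norm closure of $\cP_0$ is a C$^*$-tensor category. It has duals, inherited from $\cC$, and a simple unit by Proposition \ref{prop:Evaluable}. Its morphism spaces are therefore finite dimensional \cite[Lemma 3.2]{LR}, and it equals $\cP_0$. Let $\cP$ be its completion under direct sums and subobjects. By Lemma \ref{lem:Triangular} and Proposition \ref{prop:Evaluable}, $\Pi\colon\cC\to\cP$ is a degeneration.

If $\Pi Y_0$ were simple, its dual would be too, and each would have a single degree. Their product contains $\one$, so it would be concentrated in degree $0$. But by hypothesis $(e^\mu_{\ol{Y_0}\ot Y_0})_\Lambda\ne0$ for some $\mu\ne0$.

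Finally, if $g\in\cT$, then $Q_{g,m_n}=1$, so $\Pi g$ has degree $0$. Hence $c^0_{g,X}=\Pi(c_{g,X})$ and $c^0_{X,g}=\Pi(c_{X,g})$, which gives the last claim.
\end{proof}

\section{Identifying the lower order terms}\label{sec:Roots}

In this section $\Pi$, $L$, $\beta$ and $R=\beta\Theta$ are as in Theorem \ref{thm:Helper}. By an \emph{operator} we mean a family $x_X\in\End^s(\Pi X)$, natural in $X\in\cC$. We write $(\Delta x)_{X,Y}=x_{X\ot Y}$, and we say $x$ has degree $\alpha$ if it shifts degrees by $\alpha$. A homomorphism $k\colon L\to\mathbb R_{>0}$ defines an operator, acting on $X_\mu$ by $k(\mu)$, and $\Delta k=k\ot k$.

Theorem \ref{thm:Helper}(4) allows us to use the usual leg notation for $R$. The hexagon identities and the naturality of $c$ become
\begin{equation}\label{eq:QT}
(\Delta\ot1)R=R_{13}R_{23},\qquad(1\ot\Delta)R=R_{13}R_{12},\qquad R\,\Delta x=\Delta^{\mathrm{op}}x\,R,
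\end{equation}
where $\Delta^{\mathrm{op}}x=u^{-1}(\Delta x)u$ is obtained by exchanging the legs.

\begin{defn}
A \emph{root vector} is a nonzero even or odd operator $E$ of degree $\alpha>0$ such that
$$
\Delta E=E\ot k+k^{-1}\ot E
$$
for some homomorphism $k\colon L\to\mathbb R_{>0}$. It is \emph{quantum} if $k\ne1$.
\end{defn}

The operator $F=E^*$ has the same form of coproduct. A root vector is nonzero on $\Pi X_0$, since otherwise it would vanish on all tensor powers. It is nilpotent on every object, and a normal nilpotent element of a C$^*$-algebra is zero. Hence
\begin{equation}\label{eq:NotNormal}
[E,E^*]\ne0.
\end{equation}

\subsection{Ruling out odd root vectors}

\begin{lem}\label{lem:Even}
Every root vector is even.
\end{lem}

\begin{proof}
Suppose $E$ is odd, and put $x=EF+FE\ge0$. We have
$$
Ek^{-1}\ot kF=k^{-1}E\ot Fk,\qquad Fk^{-1}\ot kE=k^{-1}F\ot Ek.
$$
Odd operators in different legs anticommute, so the cross terms in $\Delta x$ cancel, and $\Delta x=x\ot k^2+k^{-2}\ot x$. Since $x_\one=0$, this operator kills the image of the coevaluation $\one\to\ol X\ot X$. Both summands are positive, so $k^{-2}\ot x_X$ kills it as well. Hence $x_X=0$ for all $X$, and $E=0$.
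\end{proof}

\subsection{The Cartan matrix}

\begin{lem}\label{lem:Root}
If $E$ is a root vector of degree $\alpha$, then $k^{-2}=\beta(\alpha,\cdot)=\beta(\cdot,\alpha)$, and
\begin{equation}\label{eq:Theta}
[\Theta_\alpha,E\ot k]=(k^3-k^{-1})\ot E.
\end{equation}
\end{lem}

\begin{proof}
We sort the terms of $R\,\Delta x=\Delta^{\mathrm{op}}x\,R$ by their degree in the first leg. For $x=E$, the terms of degree $\alpha$ give $\beta(E\ot k)=(E\ot k^{-1})\beta$, that is, $\beta(\alpha,\cdot)=k^{-2}$. For $x=F$, the terms of degree $0$ give $\beta(k^{-1}\ot F)=(k\ot F)\beta$, that is, $\beta(\cdot,\alpha)=k^{-2}$. For $x=E$, the terms of degree $0$ give
$$
\beta(k^{-1}\ot E)+\beta\Theta_\alpha(E\ot k)=(k\ot E)\beta+(E\ot k^{-1})\beta\Theta_\alpha.
$$
Here $(k\ot E)\beta=\beta(k^3\ot E)$. Moving $\beta$ to the left and cancelling it gives \eqref{eq:Theta}.
\end{proof}

In particular $k$ is determined by $\alpha$, and we denote it by $k_\alpha$.

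\begin{lem}\label{lem:Commutator}
Let $E,E'$ be quantum root vectors of degrees $\alpha,\alpha'$. If $\alpha\ne\alpha'$, then $[E,E'^*]=0$. If $\alpha=\alpha'$, then $[E,E'^*]$ is a scalar multiple of $k_\alpha^2-k_\alpha^{-2}$.
\end{lem}

\begin{proof}
Put $x=[E,E'^*]$ and $K=k_\alpha k_{\alpha'}$. By Lemma \ref{lem:Root}, $k_\alpha(\alpha')=k_{\alpha'}(\alpha)$. So the cross terms cancel, and $\Delta x=x\ot K+K^{-1}\ot x$.

If $\alpha>\alpha'$ and $x\ne0$, then $x$ is a root vector of degree $\alpha-\alpha'$. Lemma \ref{lem:Root} then gives $K=k_\alpha k_{\alpha'}^{-1}$, so $k_{\alpha'}=1$, a contradiction. If $\alpha<\alpha'$, we apply this argument to $x^*$.

If $\alpha=\alpha'$, then $x$ has degree $0$. The leading term of $R\,\Delta x=\Delta^{\mathrm{op}}x\,R$ gives $\Delta x=\Delta^{\mathrm{op}}x$, that is,
$$
x\ot(K-K^{-1})=(K-K^{-1})\ot x.
$$
Since $K\ne1$, the claim follows.
\end{proof}

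\begin{prop}\label{prop:Cartan}
Up to scalars, there are finitely many quantum root vectors $E_i$. Suitably normalized, and together with $k_i=k_{\alpha_i}$, they satisfy the relations of an algebra $U$ as in Section \ref{sec:Quantum}. Moreover $\beta=\beta'\beta_0$, where the positive bicharacter $\beta'$ is trivial when either argument lies in $L\cap\sum_i\mathbb Q\alpha_i$.
\end{prop}

\begin{proof}
Let $E$ be a quantum root vector of degree $\alpha$, and put $v=k(\alpha)$, so that $kEk^{-1}=vE$. By Lemma \ref{lem:Commutator} and \eqref{eq:NotNormal}, $[E,F]$ is a nonzero real multiple of $k^2-k^{-2}$. If $v=1$, taking traces on the eigenspaces of $k$ gives $k=1$, which is excluded. So we may rescale $E$ to get
$$
[E,F]=\varepsilon\,\frac{k^2-k^{-2}}{v-v^{-1}},\qquad\varepsilon=\pm1.
$$
For $S\in\cD$, the Hilbert space $\Hom(S,\Pi X)$ is now a finite dimensional $U_v(\mathfrak{sl}_2)$-module, with generators $E$, $\varepsilon F$ and $k>0$. As $E\ne0$, one of these modules has a highest weight vector $\xi$ of weight $n>0$. Then $\|F\xi\|^2=\varepsilon[n]_v\|\xi\|^2$, so $\varepsilon=1$.

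The eigenvalues of $k^2$ are integer powers of $v$. Hence $k^2(\mu)=v^{\langle\mu,\alpha^\vee\rangle}$ for a homomorphism $\alpha^\vee\colon L\to\mathbb Z$ with $\langle\alpha,\alpha^\vee\rangle=2$. By the representation theory of $U_v(\mathfrak{sl}_2)$, the reflection $\mu\mapsto\mu-\langle\mu,\alpha^\vee\rangle\alpha$ permutes the degrees occurring in $\Pi X_0$.

Now let $E'$ be a quantum root vector of degree $\alpha'$ with $[E',F]=0$. The same $U_v(\mathfrak{sl}_2)$ acts on the finite dimensional space $\End(\Pi X)$ by the adjoint action, and
$$
\ad(F)y=(Fy-k^{-1}ykF)k^{-1}.
$$
Since $k_\alpha(\alpha')=k_{\alpha'}(\alpha)$, this vanishes for $y=E'k_{\alpha'}^{-1}$. So $y$ is a lowest weight vector of weight $a=\langle\alpha',\alpha^\vee\rangle$, and it is nonzero for $X=X_0$. It follows that
\begin{equation}\label{eq:Serre}
a\le0\qquad\text{and}\qquad\ad(E)^{1-a}(E'k_{\alpha'}^{-1})=0.
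\end{equation}
If there were a root vector of degree $\alpha$ independent of $E$, then by Lemma \ref{lem:Commutator} we could subtract a multiple of $E$ to make it commute with $F$. This would give $2\le0$. So each degree carries at most one quantum root vector up to scalars. These degrees $\alpha_i$ are differences of degrees in $\Pi X_0$, so there are finitely many. By Lemma \ref{lem:Commutator}, \eqref{eq:Serre} applies to $E_i,E_j$ for all $i\ne j$.

It remains to check that $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$ has finite type. The reflections permute a finite generating set of $L$, so they generate a finite group. Choose an invariant inner product on $L\ot\mathbb R$. Then $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$, and $(\alpha_i,\alpha_j)\le0$ for $i\ne j$. A linear relation can be written $\sum n_i\alpha_i=\sum n'_j\alpha_j$, with nonnegative integer coefficients and disjoint supports. The common value has nonpositive squared length, so it is $0$. All $\alpha_i$ are positive in $L$, so all coefficients vanish. The $\alpha_i$ are thus independent, and $(a_{ij})$ has finite type.

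Finally, Lemma \ref{lem:Root} gives
$$
\beta(\alpha_i,\mu)=\beta(\mu,\alpha_i)=v_i^{-\langle\mu,\alpha_i^\vee\rangle}.
$$
In particular $v_i^{a_{ij}}=v_j^{a_{ji}}$. Pull $\beta_0$ back to $L$ using the $\alpha_i^\vee$. Then $\beta'=\beta/\beta_0$ is trivial on each $\alpha_i$ in either argument. Being positive, it is trivial on $L\cap\sum_i\mathbb Q\alpha_i$.
\end{proof}

\subsection{Eliminating other lower order terms}

\begin{prop}\label{prop:Unique}
$\Theta=\Theta^0$.
\end{prop}

\begin{proof}
The bicharacter $\beta'$ commutes with the action of $U\ot U$. So by Fact \ref{fact:R}, $\beta\Theta^0$ satisfies the first two identities of \eqref{eq:QT}, and it satisfies the third for $x\in U$. The first two identities determine $\Theta$ and $\Theta^0$ from their values on $\Pi X_0\ot\Pi X_0$.

Suppose these values differ, and let $\alpha>0$ be minimal with $\Theta_\alpha\ne\Theta_\alpha^0$ on $\Pi X_0\ot\Pi X_0$. The same identities show that $\Theta_\gamma=\Theta^0_\gamma$ on all pairs of objects for $\gamma<\alpha$. Put $\Xi=\Theta_\alpha-\Theta^0_\alpha$ and $k=\beta(\cdot,\alpha)^{-1/2}$. We have
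$$
(\Delta\ot1)\Theta=(\beta_{23}^{-1}\Theta_{13}\beta_{23})\,\Theta_{23},
$$
and likewise for $\Theta^0$. Subtract, and take the terms of degree $\alpha$ in the third leg. The products of two terms of lower degree cancel, leaving
$$
(\Delta\ot1)\Xi=\Xi_{13}(1\ot k^2\ot1)+\Xi_{23}.
$$
Choose a basis $y_l$ of the degree $\alpha$ part of $\End^s(\Pi X_0)$, consisting of even and odd elements, and write $\Xi_{X,X_0}=\sum_l k\,x_l\ot y_l$. Each $x_l$ is an operator of degree $-\alpha$, with the parity of $y_l$. The last display says that $\Delta x_l=x_l\ot k+k^{-1}\ot x_l$.

Choose $l$ with $x_l\ne0$, and put $E=x_l^*$. Then $E$ is a root vector of degree $\alpha$, and it is even by Lemma \ref{lem:Even}. We claim that $[\Xi,E\ot k]=0$.
\begin{itemize}
\item If $k\ne1$, then $E$ is a multiple of some $E_i$. So \eqref{eq:Theta} holds for $\Theta^0$ as well as for $\Theta$, with the same proof, and we subtract.
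\item If $k=1$, then $\beta(\alpha_i,\alpha)=1$, so $\langle\alpha,\alpha_i^\vee\rangle=0$ for all $i$. The Cartan matrix is invertible, so $\alpha$ is not a sum of simple roots, and $\Theta^0_\alpha=0$. The claim is now \eqref{eq:Theta}.
\end{itemize}
On the other hand, $ky_j=k(\alpha)y_jk$ and $k(\alpha)Ek=kE$, so
$$
[\Xi,E\ot k]=\sum_j k\,[x_j,E]\ot y_jk.
$$
The $y_jk$ are independent, so $[E^*,E]=[x_l,E]=0$. This contradicts \eqref{eq:NotNormal}.
\end{proof}

\appendix
\section{The proof of Lemma \ref{lem:Channels}}\label{sec:Appendix}

Let $r\colon\one\to\ol X\ot X$ and $\bar r\colon\one\to X\ot\ol X$ solve the conjugate equations. Decompose $\ol X\ot X$ using isometries $w\colon g\to\ol X\ot X$ with $g$ simple, and put
$$
a=(\bar r^*\ot1_X)(1_X\ot w),\qquad b=(w^*\ot1_Y)(1_{\ol X}\ot Q_{X,Y})(r\ot1_Y).
$$
Then $Q_{X,Y}$ is the sum of the $(a\ot1)(1\ot b)$. We must show that $g$ is Hermitian whenever $b\ne0$.

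The morphisms $c'_{X,Y}=(c_{X,Y}^*)^{-1}$ form a second braiding, and $Q=c'^{-1}c$. Fix an object $V$. We compute $Q_{X\ot V,Y}$ in two ways. First, by \eqref{eq:Left},
\begin{equation}\label{eq:A1}
Q_{X\ot V,Y}=(1\ot Q_{V,Y})\,(1\ot c_{V,Y})^{-1}(Q_{X,Y}\ot1)(1\ot c_{V,Y}).
\end{equation}
Second, by \eqref{eq:Left} and the naturality of $c'_{X,V\ot Y}$,
\begin{align*}
Q_{V\ot X,Y}&=(1\ot c'_{X,Y})^{-1}(Q_{V,Y}\ot1)(1\ot c'_{X,Y})\,(1\ot Q_{X,Y})\\
&=(c'_{X,V}\ot1)(1\ot Q_{V,Y})(c'_{X,V}\ot1)^{-1}\,(1\ot Q_{X,Y}).
\end{align*}
We conjugate this by $c'_{X,V}\ot1$. Using the naturality of $Q$, and then of $c'_{X\ot Y,V}$, we get
\begin{equation}\label{eq:A2}
\begin{aligned}
Q_{X\ot V,Y}&=(1\ot Q_{V,Y})\,(c'_{X,V}\ot1)^{-1}(1\ot Q_{X,Y})(c'_{X,V}\ot1)\\
&=(1\ot Q_{V,Y})\,(1\ot c'_{Y,V})(Q_{X,Y}\ot1)(1\ot c'_{Y,V})^{-1}.
\end{aligned}
\end{equation}
Now compare \eqref{eq:A1} with \eqref{eq:A2}, and cancel $1\ot Q_{V,Y}$. Bending the strand $X$ with $r$ and applying $w^*$ gives
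$$
(1_g\ot c_{V,Y})^{-1}(b\ot1_V)\,c_{V,Y}=(1_g\ot c'_{Y,V})(b\ot1_V)\,(c'_{Y,V})^{-1}.
$$
On each side we slide $b$ past $V$. Since $(c'_{g,V})^{-1}=c_{g,V}^*$, the result is
$$
\big((c_{V,g}-c_{g,V}^*)\ot1_Y\big)(1_V\ot b)=0.
$$
Compose on the right with $1_V\ot b^*$, and take the partial trace over $Y$. If $b\ne0$, the partial trace of $bb^*$ is a nonzero scalar on $g$. Hence $c_{V,g}=c_{g,V}^*$. \qed

\begin{thebibliography}{ABRR}

\bibitem[ABRR]{ABRR} D. Arnaudon, E. Buffenoir, E. Ragoucy and Ph. Roche, \emph{Universal solutions of quantum dynamical Yang--Baxter equations}, Lett. Math. Phys. \textbf{44} (1998).

\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, \emph{A characterization of quantum groups}, J. Reine Angew. Math. \textbf{577} (2004).

\bibitem[BJL]{BJL} D. Bisch, V. F. R. Jones and Z. Liu, \emph{Singly generated planar algebras of small dimension, Part III}, Trans. Amer. Math. Soc. \textbf{369} (2017).

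\bibitem[Dav]{Dav} A. Davydov, \emph{Quasitriangular structures on cocommutative Hopf algebras}, arXiv:q-alg/9706007.

\bibitem[DR]{DR} S. Doplicher and J. E. Roberts, \emph{A new duality theory for compact groups}, Invent. Math. \textbf{98} (1989).

\bibitem[Gal]{Gal} C. Galindo, \emph{On braided and ribbon unitary fusion categories}, Canad. Math. Bull. \textbf{57} (2014), arXiv:1209.2022.

\bibitem[Izu]{Izu} M. Izumi, \emph{Non-commutative Poisson boundaries and compact quantum group actions}, Adv. Math. \textbf{169} (2002).

\bibitem[Jon]{Jon} V. F. R. Jones, \emph{The planar algebra of a bipartite graph}, in Knots in Hellas '98, World Scientific, 2000.

\bibitem[KS]{KS} A. Klimyk and K. Schm\"udgen, \emph{Quantum groups and their representations}, Springer, 1997.

\bibitem[KW]{KW} D. Kazhdan and H. Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. \textbf{16} (1993).

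\bibitem[Liu]{Liu} Z. Liu, \emph{Yang--Baxter relation planar algebras}, arXiv:1507.06030.

\bibitem[LMP]{LMP} Z. Liu, K. Morrison and D. Penneys, \emph{$1$-supertransitive subfactors with index at most $6\frac15$}, Comm. Math. Phys. \textbf{334} (2015).

\bibitem[LR]{LR} R. Longo and J. E. Roberts, \emph{A theory of dimension}, $K$-Theory \textbf{11} (1997), arXiv:funct-an/9604008.

\bibitem[Lus]{Lus} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[M\"ug]{Mug} M. M\"uger, \emph{Galois theory for braided tensor categories and the modular closure}, Adv. Math. \textbf{150} (2000), arXiv:math/9812040.

\bibitem[NT]{NT} S. Neshveyev and L. Tuset, \emph{Compact quantum groups and their representation categories}, Soc. Math. France, 2013.

\bibitem[NY1]{NY1} S. Neshveyev and M. Yamashita, \emph{Poisson boundaries of monoidal categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), arXiv:1405.6572.

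\bibitem[NY2]{NY2} S. Neshveyev and M. Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. \textbf{345} (2016), arXiv:1501.07390.

\bibitem[Pin1]{Pin1} C. Pinzari, \emph{The representation category of the Woronowicz quantum group $S_\mu U(d)$ as a braided tensor C$^*$-category}, Internat. J. Math. \textbf{18} (2007).

\bibitem[Pin2]{Pin2} C. Pinzari, \emph{The braided Doplicher--Roberts program and the Finkelberg--Kazhdan--Lusztig equivalence: a historical perspective, recent progress, and future directions}, arXiv:2602.08348.

\bibitem[Ros]{Ros} M. Rosso, \emph{Quantum groups and quantum shuffles}, Invent. Math. \textbf{133} (1998).

\bibitem[TW]{TW} I. Tuba and H. Wenzl, \emph{On braided tensor categories of type $BCD$}, J. Reine Angew. Math. \textbf{581} (2005), arXiv:math/0301142.

\bibitem[Wen]{Wen} H. Wenzl, \emph{Quantum groups and subfactors of type $B$, $C$, and $D$}, Comm. Math. Phys. \textbf{133} (1990).

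\bibitem[Wor]{Wor} S. L. Woronowicz, \emph{Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups}, Invent. Math. \textbf{93} (1988).

\end{thebibliography}

\end{document}
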